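\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{intro}{Theorem}[section]
\newtheorem{cintro}[intro]{Corollary}
\newtheorem{ques}[intro]{Question}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\hh}{\mathcal{H}}
\newcommand{\nn}{\mathcal{N}}
\newcommand{\rr}{\mathcal{R}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\bb}{\mathcal{B}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Diophantine approximation on projective homogeneous varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
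\noindent We find the Hausdorff dimension of the set of very well approximable points on every projective homogeneous variety over $\Q$, for every height and for the Riemannian distance. In Picard number one we prove the full Khintchine--Jarn\'{\i}k law. The same argument gives this law for each of Schmidt's angles between a real and a rational subspace. The main tool is a Minkowski type theorem for the cusps of an arithmetic locally symmetric space.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper determines the size of the sets of very well approximable points on an arbitrary projective homogeneous variety, when distances are measured with a Riemannian metric. It also gives the metric theory of all the angles between subspaces introduced by Schmidt in 1967. As in Dru\c{t}u's treatment of quadrics \cite{Dr}, rational points are cusps of a locally symmetric space, and heights are values of Busemann functions. Our lower bound for Hausdorff measure comes from showing that the cusps hit a given target with definite probability. We prove a hitting estimate of this kind in which the target may have any shape in the variety.

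\subsection{Sets of very well approximable points}

Let $G$ be a connected semisimple $\Q$-group, $P$ a proper parabolic $\Q$-subgroup, and $X=P\backslash G$. Let $d=\dim X$. Fix a Riemannian distance on the compact manifold $X(\R)$, and a height $H$ on $X(\Q)$ attached to an ample line bundle $L$. An \emph{approximating function} is a positive non-increasing function $\psi$ on $(0,\infty)$ which tends to $0$ at infinity. We study the set
$$
W(\psi)=\{x\in X(\R)\;;\;\dist(x,v)<\psi(H(v))\mbox{ for infinitely many }v\in X(\Q)\},
$$
written $W_\tau$ when $\psi(T)=T^{-\tau}$. Hausdorff measure and dimension are denoted by $\hh^s$ and $\dim_H$.

For $X=\mathbb{P}^n$ the theorems of Khintchine and Jarn\'{\i}k give $\hh^s(W(\psi))$ for all $s$ and $\psi$. In particular $\dim_H W_\tau=(n+1)/\tau$ for $\tau\geq (n+1)/n$.

\subsection{Known results on homogeneous varieties}

For quadrics, the Hausdorff theory begins with \cite{Dr}. Khintchine type theorems were proved by Kleinbock and Merrill \cite{KM} for spheres, and by Fishman, Kleinbock, Merrill and Simmons \cite{FKMS} in general; see also \cite{FMS}. Kleinbock and de Saxc\'e \cite{KS} ask how far the theory extends to other varieties.

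De Saxc\'e \cite{dS1} developed a theory for all varieties $P\backslash G$ and all heights, including a Khintchine theorem. It is formulated for a Carnot--Carath\'eodory distance, which is equivalent to a Riemannian one only when the unipotent radical $U$ of $P$ is abelian. The same kind of distance appears in earlier work on the Heisenberg group \cite{HP}. For finer results on quadrics, Grassmannians and other flag varieties of rank one, see \cite{KY,Pf1,dS2,PY}.

The restriction on the distance comes from the method. A diagonal flow maps a small Carnot--Carath\'eodory ball onto a set of bounded shape, so approximation becomes a question about a single geodesic ray. If $U$ is not abelian, the flow maps a Riemannian ball onto a set which is very long in some directions and very thin in others. Accordingly, the generalization sketched in \cite[\S4.5]{Dr} assumes that the flow acts on $U$ by homotheties. To our knowledge, for the Riemannian distance even the exponent of almost every point was unknown in general.

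\subsection{Very well approximable points on homogeneous varieties}

Let $P_i$, $i\in I$, be the maximal parabolic $\Q$-subgroups containing $P$. For $J\subset I$ put
$$
P_J=\bigcap_{i\in J}P_i,\qquad X_J=P_J\backslash G,\qquad d_J=\dim X_J,
$$
and let $\pi_J:X\to X_J$ be the projection. Thus $X_I=X$, and $X_\emptyset$ is a point. The Picard group of $X_J$ over $\Q$ has a basis $(L_i)_{i\in J}$, where $L_i$ is the pull-back of the ample generator for $X_{\{i\}}$. Write
$$
L=\sum_{i\in I}\chi_iL_i,\qquad -K_{X_J}=\sum_{i\in J}a_{J,i}L_i .
$$
All these coefficients are positive. We put $a_{J,i}=0$ for $i\notin J$, so that $a_J\in\R^I$, and we write $a=a_I$. Finally let
$$
\Sigma=\{h\in[0,\infty)^I\;;\;\la\chi,h\ra=1\}.
$$

\begin{intro}\label{T1}
\begin{itemize}
\item[\textbf{(1)}] For every $\tau>0$ and every non-empty open set $O\subset X(\R)$,
$$
\dim_H (W_\tau\cap O)=\delta(\tau):=\max_{h\in\Sigma}\ \min_{J\subset I}\left(d-d_J+\frac{\la a_J,h\ra}{\tau}\right).
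$$
\item[\textbf{(2)}] The set $W_\tau$ has full Lebesgue measure for $\tau<\tau_0$ and measure zero for $\tau>\tau_0$, where
$$
\tau_0=\max_{h\in\Sigma}\ \min_{\emptyset\neq J\subset I}\frac{\la a_J,h\ra}{d_J}.
$$
\end{itemize}
\end{intro}

As an example take the variety of flags (point, line) in $\mathbb{P}^2$, and let $H_1,H_2$ be the heights of the point and of the line. Here $d=3$, $a=(2,2)$, and the two quotients have $d_{\{i\}}=2$, $a_{\{i\},i}=3$. For $H=H_1H_2$ we get $\tau_0=2/3$, and $\delta(\tau)=2/\tau$ for $\tau\geq2/3$. For $H=H_1H_2^2$ we get $\tau_0=6/13$ and
$$
\delta(\tau)=\frac{2\tau+6}{5\tau}\quad\mbox{for }\tfrac{6}{13}\leq\tau\leq2,\qquad
\delta(\tau)=\frac2\tau\quad\mbox{for }\tau\geq2 .
$$

When $P$ is maximal, that is when $X$ has Picard number one over $\Q$, we can treat all approximating functions.

\begin{intro}\label{T2}
Assume that $P$ is maximal, and define $b>0$ by $-K_X=bL$. For every approximating function $\psi$ and every $s\in(0,d]$,
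$$
\hh^s(W(\psi))=\begin{cases}
0 & \mbox{if }\sum_{q\geq1}q^{b-1}\psi(q)^s<\infty,\\
\hh^s(X(\R)) & \mbox{if }\sum_{q\geq1}q^{b-1}\psi(q)^s=\infty .
\end{cases}
$$
\end{intro}

This covers, among others, all isotropic Grassmannians of symplectic and hermitian forms, and the unit sphere of $\C^n$ with its $\Q(i)$-rational points and its Euclidean distance.

Because the distance is the ordinary one, Theorem \ref{T1} also applies to classical simultaneous approximation. For $M\subset\R^n$, let $\mathcal{S}_\alpha(M)$ be the set of $x\in M$ such that $\|qx-p\|\leq q^{-\alpha}$ for infinitely many $(p,q)\in\Z^n\times\N$. The points $p/q$ need not lie on $M$.

\begin{cintro}\label{C3}
Embed $X$ in $\mathbb{P}^n$ by the complete linear system of a very ample line bundle $L$, and let $M=X(\R)\cap\R^n$. Then $\dim_H\mathcal{S}_\alpha(M)=\delta(1+\alpha)$ for every $\alpha>1$.
\end{cintro}

For a quadric in $\R^n$ this is the value $(n-1)/(1+\alpha)$ found in \cite{Dr}.

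\medskip
\noindent\textit{Outline of the proofs.}
The upper bounds are covering arguments. For the lower bounds we work with a random base point $g\in\Gamma\backslash G(\R)$, where $\Gamma$ is an arithmetic lattice. Each rational point $v$ is a cusp, which has a direction in $X(\R)$ and a vector of Busemann functions as seen from $g$. This gives a random discrete subset $\Lambda_g$ of the cone $Y=X(\R)\times\R^I$. Theorem \ref{mink} bounds the probability that $\Lambda_g$ misses a star-shaped set $S\subset Y$. For maximal $P$ the bound is $O(1/\mathrm{vol}\,S)$.

For $X=\mathbb{P}^n$ this is the random Minkowski theorem of Athreya and Margulis \cite{AM}, which comes from the variance of the number of points in $S$, as in Schmidt's work \cite{Sc1}. Kelmer and Yu \cite{KY} computed this variance for light cones, using Eisenstein series. In general that approach fails, since the variance can be infinite, already for Grassmannians \cite{Ki,Pf2}.

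We count the points with \emph{signs} instead. The weights are supported in $S$, they have non-zero mean, and they cancel the poles of the Eisenstein series which make the variance large. Removing poles by differential operators and by zeta factors is a classical device; see \cite{Ma} and \cite{BK}. What we need is that one choice of weights works for all targets and respects their support.

Finally we take for $S$ a neighborhood of a fractal test set $\Omega$. This shows that almost every translate of the approximable set meets $\Omega$, which forces it to be large. This last step is an intersection argument in the manner of Marstrand and Mattila \cite{Mat}, and it plays the role that ubiquity has in \cite{Dr}.

\subsection{Angles between subspaces}

Let $A,B\subset\R^n$ be subspaces of dimensions $k,l\in[1,n-1]$, and let
$$
\angle_1(A,B)\leq\dots\leq\angle_{\min(k,l)}(A,B)
$$
be their principal angles. If $B$ is rational, its height $H(B)$ is the covolume of $B\cap\Z^n$. Schmidt \cite{Sc2} asked how small $\angle_j(A,B)$ can be made in terms of $H(B)$.

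For the last angle, $j=\min(k,l)$, de Saxc\'e \cite{dS2} found the optimal exponent and developed the metric theory. That angle can be read off from a diagonal orbit. For the other angles, Moshchevitin \cite{Mo} proved a convergence theorem for the first angle between two planes in $\R^4$. We know of no divergence result for them. The next theorem treats every angle that is not identically zero.

\begin{intro}\label{T4}
Let $\max(0,k+l-n)<j\leq\min(k,l)$, and put $c=j(n-k-l+j)$. Let $W_j(\psi)$ be the set of $A\in\mathrm{Gr}(k,n)$ such that $\angle_j(A,B)<\psi(H(B))$ for infinitely many rational $B$ of dimension $l$. If $s=k(n-k)-c+\sigma$ with $0<\sigma\leq c$, then
$$
\hh^s(W_j(\psi))=\begin{cases}
0 & \mbox{if }\sum_{q\geq1}q^{n-1}\psi(q)^\sigma<\infty,\\
\hh^s(\mathrm{Gr}(k,n)) & \mbox{if }\sum_{q\geq1}q^{n-1}\psi(q)^\sigma=\infty .
\end{cases}
$$
In particular, the exponent of the $j$-th angle equals $n/c$ for almost every $A$. For $\psi(T)=T^{-\tau}$ with $\tau\geq n/c$, one has $\dim_H W_j(\psi)=k(n-k)-c+n/\tau$.
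\end{intro}

\subsection{Open questions}

Theorem \ref{T4} settles the metric form of Schmidt's question. It does not give the least exponent over all suitably irrational $A$, which can be smaller than the generic one. For the first angle between two planes in $\R^4$ the least exponent is $3$ \cite{Jo}, whereas $n/c=4$. We also leave open the following.

\begin{ques}
When $P$ is not maximal, what is $\hh^{\delta(\tau)}(W_\tau)$, and which series governs $\hh^s(W(\psi))$?
\end{ques}

\subsection{Organization of the paper}

Section \ref{S2} describes the cusps and states the results on Eisenstein series that we use. Section \ref{S3} proves the Minkowski type theorem. Section \ref{S4} deduces the Diophantine statements from it, and uses no automorphic forms.

\section{Preliminaries on cusps and Eisenstein series}\label{S2}

\subsection{Notation and conventions}

We write $f\ll g$ for $f\leq Cg$ with $C$ constant, and $f\asymp g$ when also $g\ll f$. The open $r$-neighborhood of a set $A$ is $\nn_r(A)$. Inequalities between vectors of $\R^I$ are meant coordinatewise. We regard $\C^J$ as a subspace of $\C^I$ by adding zero coordinates. A \emph{vertical tube} is a subset of $\C^I$ on which $\re u$ is bounded. Groups act on the right.

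Without changing $X$, we may assume that $G$ is simply connected and that no $\Q$-simple factor acts trivially on $X$. Then all these factors are $\Q$-isotropic, and $G$ has strong approximation.

Fix a minimal parabolic $\Q$-subgroup $P_0=M_0N\subset P$. Let $P=MU$ be the Levi decomposition with $M\supset M_0$. Let $\A$ be the ring of adeles. Fix a maximal compact subgroup $K=K_\infty K_f$ of $G(\A)$ in good position \cite[I.1.4]{MW}, with $K_f=\prod K_p$, every $K_p$ special and almost every $K_p$ hyperspecial. Then $G(\A)=P_0(\A)K$. With $\Gamma=G(\Q)\cap K_f$ we have
$$
G(\Q)\backslash G(\A)/K_f=\Gamma\backslash G(\R).
$$
Let $\mu$ be the invariant probability measure on this space.

\subsection{Busemann functions and heights}

Let $\omega_i$ be the $\Q$-character of $P_i$ corresponding to $L_i$. Its sign is chosen so that $P_J$ acts on the Lie algebra of its unipotent radical with determinant $\prod_i\omega_i^{a_{J,i}}$. Define $t=(t_i)_{i\in I}:G(\A)\to\R^I$ by
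$$
t_i(pk)=-\log|\omega_i(p)|_\A\qquad(p\in P_i(\A),\ k\in K).
$$
Every $v\in X(\Q)$ is a coset $P\gamma$ with $\gamma\in G(\Q)$. Put $H_i(v)=e^{t_i(\gamma)}$. This is a height attached to $L_i$. It is bounded below, it depends only on $\pi_{\{i\}}(v)$, and $H\asymp\prod_iH_i^{\chi_i}$ \cite[\S2]{FMT}.

On the symmetric space $G(\R)/K_\infty$, the function $g\mapsto t_i(\gamma g)$ is a positive multiple of a Busemann function based at the cusp $\pi_{\{i\}}(v)$. Writing $\gamma=pk$ we get $t(\gamma g)=t(\gamma)+t(kg)$. Hence
\begin{equation}\label{cocycle}
t_i(\gamma g)=\log H_i(v)+O(1),
\end{equation}
uniformly in $v$, for $g$ in any compact subset of $G(\R)$.

Let $\sigma_J$ be the $K_\infty$-invariant probability measure on $X_J(\R)$. Put
$$
Y_J=X_J(\R)\times\R^J,\qquad dm_J=e^{\la a_J,t\ra}\,d\sigma_J\,dt,\qquad Y=Y_I,\quad m=m_I .
$$
For a function $\varphi$ on $X(\R)$, let $\varphi_J$ be the density, with respect to $\sigma_J$, of the push-forward of $\varphi\,d\sigma_I$. This is the mean of $\varphi$ on the fibers of $\pi_J$. Likewise, for a function $f$ on $Y$, let $f_J$ be the density, with respect to $m_J$, of the push-forward of $f\,dm$ to $Y_J$. Thus $f_I=f$ and $f_\emptyset=\int f\,dm$.

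Let $P(\A)^1$ be the common kernel of the $|\omega_i|_\A$ in $P(\A)$. The map $y(g)=(Pg_\infty,t(g))$ identifies $P(\A)^1\backslash G(\A)/K_f$ with $Y$, and $m$ is the invariant measure. Define
$$
\Lambda_g=\{y(\gamma g)\;;\;\gamma\in P(\Q)\backslash G(\Q)\},\qquad
\Theta f(g)=\sum_{\gamma\in P(\Q)\backslash G(\Q)}f(y(\gamma g)).
$$
For $g\in G(\R)$ and $v=P\gamma$ we have $y(\gamma g)=(vg,t(\gamma g))$. Since $P(\Q)\backslash P(\A)^1$ has finite volume, unfolding gives the Siegel--Weil mean value formula
\begin{equation}\label{siegel}
\int\Theta f\,d\mu=c_0\int_Yf\,dm\qquad(f\geq0),
\end{equation}
with a constant $c_0>0$.

\begin{lemma}\label{count}
For $T_i\geq1$, the number of $v\in X_J(\Q)$ with $H_i(v)\leq T_i$ for all $i\in J$ is $\ll\prod_{i\in J}T_i^{a_{J,i}}$.
\end{lemma}

\begin{proof}
Apply (\ref{siegel}) to $X_J$ and to the indicator function $f$ of $\{t_i\leq\log T_i+C\mbox{ for all }i\in J\}$. By (\ref{cocycle}), if $C$ is large then $\Theta f$ is at least the required number on a fixed neighborhood of the identity.
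\end{proof}

\subsection{Eisenstein series}\label{eis}

For a $K_\infty$-finite function $\varphi$ on $X_J(\R)$ and $u\in\C^J$ put
$$
E_J(g,\varphi,u)=\sum_{\gamma\in P_J(\Q)\backslash G(\Q)}\varphi(P_J\gamma g_\infty)\,e^{-\la a_J+u,\,t(\gamma g)\ra}.
$$
This is the Eisenstein series induced from the trivial representation of the Levi subgroup of $P_J$. For $J=\emptyset$ it is the constant $\varphi$. Its constant term along $P_0$ is
$$
\cc_J(g,\varphi,u)=\int_{N(\Q)\backslash N(\A)}E_J(ng,\varphi,u)\,dn .
$$

Let $F$ be a continuous function of moderate growth on $G(\Q)\backslash G(\A)/K_f$. We say that $F$ is \emph{concentrated on $P_0$} if, for every standard parabolic $\Q$-subgroup $Q\neq P_0$ (including $Q=G$), all right translates of its constant term along $Q$ are orthogonal to the cusp forms of the Levi subgroup of $Q$.

We use the following parts of Langlands' theory \cite{La,MW}.

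\begin{itemize}
\item[(E1)] The series $E_J$ converges absolutely when $\re u_i>0$ for all $i\in J$. It extends meromorphically to $\C^J$, and it is holomorphic on the \emph{unitary axis} $\re u=-a_J/2$. Where it is holomorphic, it has moderate growth, locally uniformly in $u$, and it is concentrated on $P_0$. See \cite[II.1.5, II.1.7, IV.1, VI.2]{MW}. For the last assertion, note that by (E2) the series $E_J$ is an iterated residue of a series induced from $P_0$.

\item[(E2)] Let $i\in J$ and $J'=J\setminus\{i\}$. The pole of $E_J$ along $u_i=0$ is at most simple, and
$$
\big(u_iE_J(g,\varphi,u)\big)\big|_{u_i=0}=c_{J,i}\,E_{J'}(g,\varphi_{J'},u),\qquad c_{J,i}>0 .
$$
For $J=\{i\}$ this says that the residue at the edge of the half-plane of convergence is the trivial representation. The general case follows by induction in stages. See \cite{La} and \cite[\S2]{FMT}.

\item[(E3)] Let $u\mapsto\varphi_u$ be smooth and compactly supported on the unitary axis, with values in a finite-dimensional space of $K_\infty$-finite functions. Then
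$$
\Big\|\int E_J(\cdot,\varphi_u,u)\,|du|\Big\|_{L^2(\mu)}^2\ll\int\|\varphi_u\|_{L^2(\sigma_J)}^2\,|du|,
$$
with a constant depending only on $G$ and $K$. This is part of the spectral decomposition \cite[Theorem 7.2]{Ar}, \cite[VI.2]{MW}.

\item[(E4)] A function which is concentrated on $P_0$, and whose constant term along $P_0$ vanishes, is zero \cite[Lemma 3.7]{La}.
\end{itemize}

\section{A Minkowski type theorem for cusps}\label{S3}

\subsection{Removing the poles of the constant term}

Let $R=1+\max_{J,i}a_{J,i}$, and let $\mathcal{T}$ be the tube $\{u\in\C^I\;;\;|\re u_i|\leq R\mbox{ for all }i\}$.

\begin{lemma}\label{mult}
There is an entire function $D$ on $\C^I$ with the following properties.
\begin{itemize}
\item[(a)] $D(0)\neq0$, and $D$ has polynomial growth on every vertical tube.
\item[(b)] For $\re u\geq0$, $D$ is the product of a polynomial and an absolutely convergent series $\sum_\nu c_\nu e^{-\la u,\nu\ra}$ in which all $\nu$ belong to $[0,\infty)^I$.
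\item[(c)] For every $K_\infty$-finite $\varphi$, the function $D(u)\,\cc_I(g,\varphi,u)\prod_{i\in I}u_i$ is holomorphic and of polynomial growth on $\mathcal{T}$, locally uniformly in $g$.
\end{itemize}
\end{lemma}

The essential point is that $D$ does not depend on $\varphi$.

\begin{proof}
Put $\Phi_u(g)=\varphi(Pg_\infty)e^{-\la a+u,t(g)\ra}$, and let $U^-$ be opposite to $U$. For $\re u>0$ the Bruhat decomposition gives
\begin{equation}\label{bruhat}
\cc_I(g,\varphi,u)=\sum_w\int_{V_w(\A)}\Phi_u(nwg)\,dn,\qquad V_w=U^-\cap wNw^{-1}.
\end{equation}
Here $w\in G(\Q)$ represents the shortest element of a coset of the Weyl group of $M$ in the rational Weyl group of $G$. Each integral is a product of local intertwining integrals. Let $\bb$ be a finite set of primes outside which $G$ is unramified and $K_p$ is hyperspecial.

\medskip
\noindent\textit{Step 1: the primes outside $\bb$.}
Choose a maximal torus of $M_0$ and an order on the absolute roots compatible with $P_0$. Let $\rho$ be half the sum of the positive roots, and $w_M$ the longest element of the absolute Weyl group of $M$. The sum of the roots of $U$ is $\sum_ia_i\omega_i=\rho+w_M\rho$. So the local component of $\Phi_u$ is the spherical vector of the principal series with normalized parameter $w_M\rho+\sum_iu_i\omega_i$. For a root $\beta$ of $U$ put
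$$
\ell_\beta(u)=\Big\la w_M\rho+\sum_iu_i\omega_i,\ \beta^\vee\Big\ra .
$$
The coefficients $\la\omega_i,\beta^\vee\ra$ are non-negative and not all zero. Since $w_M$ permutes the roots of $U$, the number $\ell_\beta(0)$ is the height of the positive coroot $(w_M\beta)^\vee$. Thus $\ell_\beta(0)\geq1$.

Equality holds exactly when $w_M\beta$ is simple. The simple roots outside $M$ form one orbit of the Galois $*$-action for each $i\in I$, and this action commutes with $w_M$. Therefore the $\beta$ with $\ell_\beta(0)=1$ form one orbit for each $i$. On that orbit, $\ell_\beta(u)-1$ is a positive multiple of $u_i$.

By the Gindikin--Karpelevich formula for quasi-split groups (\cite{Lai}; compare \cite[\S2]{FMT}), the primes outside $\bb$ contribute to the term $w$ of (\ref{bruhat}) the factor
\begin{equation}\label{GK}
\prod_{\beta}\frac{L^{\bb}(\ell_\beta(u),\eta_\beta)}{L^{\bb}(\ell_\beta(u)+1,\eta_\beta)},
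\end{equation}
times an exponential function of $u$ which is bounded on vertical tubes, locally uniformly in $g$. The product is over the Galois orbits of roots $\beta$ such that $-\beta$ occurs in $V_w$. Each $\eta_\beta$ is a Hecke character of order at most $2$ of the field fixed by the stabilizer of $\beta$, and $L^\bb$ is its $L$-function without the Euler factors above $\bb$. Define
$$
D_0(u)=\prod_\beta\ell_\beta(u)\,L^\bb(\ell_\beta(u)+1,\eta_\beta)\ \prod_{\ell_\beta(0)>1}(\ell_\beta(u)-1),
$$
where the products are now over all Galois orbits of roots of $U$.

The function $(z-1)L^\bb(z,\eta)$ is entire and has polynomial growth in vertical strips. For $\re z\geq2$, $L^\bb(z,\eta)$ is a non-vanishing, absolutely convergent Dirichlet series. Hence $D_0$ is entire and satisfies (a) and (b). Moreover, up to a constant, the product of (\ref{GK}) with $D_0(u)\prod_iu_i$ is a product of factors of the two forms
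$$
\ell_\beta(\ell_\beta-1)L^\bb(\ell_\beta,\eta_\beta)\qquad\mbox{and}\qquad\ell_\beta(\ell_\beta-1)L^\bb(\ell_\beta+1,\eta_\beta).
$$
It is therefore entire, with polynomial growth on vertical tubes.

\medskip
\noindent\textit{Step 2: the places $p\in\bb\cup\{\infty\}$.}
Choose a minimal parabolic $\Q_p$-subgroup $B\subset P_0$. The local component of $\Phi_u$ lies in the spherical principal series induced from $B$. Its parameter is again $w_M\rho+\sum_iu_i\omega_i$, where $w_M$ and $\rho$ now refer to the roots over $\Q_p$, counted with multiplicity.

The local integral is the standard intertwining operator from $B$ to $(B\cap M_0)\,wNw^{-1}$. It is a composition of rank one operators, one for each indivisible $\Q_p$-root $\beta$ of $U$ such that $-\beta$ occurs in $V_w$. The operator attached to $\beta$ depends only on
$$
z_\beta(u)=\Big\la w_M\rho+\sum_iu_i\omega_i,\ \beta^\vee\Big\ra .
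$$
As in Step 1, $z_\beta$ has non-negative coefficients and $z_\beta(0)>0$.

For $p=\infty$, a rank one operator is meromorphic in $z$ on the $K_\infty$-finite vectors. Its poles are at most simple and lie in $\{0,-c_\beta,-2c_\beta,\dots\}$, where $c_\beta>0$ is independent of the vector. Away from the poles it has polynomial growth in vertical strips \cite{KnS,VW}. Put
$$
D_\infty(u)=\prod_\beta\prod_{k=0}^{k_0}(z_\beta(u)+kc_\beta),
$$
with $k_0$ large enough to remove all these poles from $\mathcal{T}$.

For $p\in\bb$, a rank one operator acts on the $K_p$-fixed vector by a scalar. This scalar becomes a finite sum of exponentials after multiplication by $1-p^{-c_\beta z}$, for some $c_\beta>0$ \cite[Theorem 3.1]{Ca}. Put
$$
D_p(u)=\prod_\beta\big(1-p^{-c_\beta z_\beta(u)}\big).
$$

In both definitions $\beta$ runs over all indivisible $\Q_p$-roots of $U$. Since $z_\beta(0)>0$, neither $D_\infty$ nor $D_p$ vanishes at $0$. So $D=D_0D_\infty\prod_{p\in\bb}D_p$ satisfies (a) and (b), and each term of (\ref{bruhat}) satisfies (c).
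\end{proof}

\subsection{The variance of a signed count}

For functions $\kappa$ on $\R^I$ and $f$ on $Y$ put
$$
(\kappa*f)(x,t)=\int_{\R^I}\kappa(t-t')f(x,t')\,dt'.
$$

\begin{proposition}\label{var}
There is a smooth function $\kappa$ on $\R^I$, supported in $\{t\leq0\}$ and decaying faster than every exponential, such that
$$
\Big\|\Theta(\kappa*f)-\int_Yf\,dm\Big\|_{L^2(\mu)}\ll\sum_{\emptyset\neq J\subset I}\|f_J\|_{L^2(m_J)}
$$
for every bounded Borel function $f$ on $Y$ with compact support.
\end{proposition}

\begin{proof}
\textit{Step 1: the choice of $\kappa$.}
For a function of $t$, possibly depending also on $x$, write
$$
\widehat f(u)=\int_{\R^I}f(t)\,e^{\la a+u,t\ra}\,dt .
$$
Take a non-zero, non-negative $\vartheta\in C_c^\infty((-1,0)^I)$, and define $\kappa$ by $\widehat\kappa=D\,\widehat\vartheta$. This transform is entire and decreases rapidly on every vertical tube. Hence $\kappa$ is smooth and decays faster than every exponential. Also $\widehat\kappa(0)\neq0$.

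Multiplying a transform by a polynomial corresponds to a differential operator. Multiplying it by $e^{-\la u,\nu\ra}$ translates the support by $-\nu$. So Lemma \ref{mult}(b) shows that $\kappa$ is supported in $\{t\leq0\}$.

\medskip
\noindent\textit{Step 2: shifting the contour in the constant term.}
Assume first that $f$ is a finite sum of products of a $K_\infty$-finite function of $x$ and a function in $C_c^\infty(\R^I)$. Put $F=\Theta(\kappa*f)$. By Fourier inversion and absolute convergence,
$$
F(g)=\frac1{(2\pi)^{|I|}}\int_{\re u=(1,\dots,1)}\widehat\kappa(u)\,E_I(g,\widehat f(u),u)\,|du| .
$$
Thus $F$ has moderate growth and is concentrated on $P_0$. Its constant term $F_{P_0}$ is the same integral with $\cc_I$ in place of $E_I$. By Lemma \ref{mult}(c), the integrand is then $\Xi(u)/\prod_iu_i$, where $\Xi$ is holomorphic and rapidly decreasing on $\mathcal{T}$, locally uniformly in $g$.

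Move the variables one at a time to $\re u_i=-1/2$, collecting the residues at $u_i=0$. We obtain one term for each $J\subset I$, namely the integral of $\Xi(u)/\prod_{i\in J}u_i$ over the points $u\in\C^J$ with $\re u_i=-1/2$ for $i\in J$. This integrand has no pole where all these real parts are negative. So we may move the contour on to $\re u=-a_J/2$.

By repeated use of (E2), the integrand equals $c_J\,\widehat\kappa(u)\,\cc_J(g,\widehat f(u)_J,u)$ with $c_J>0$. Therefore
\begin{equation}\label{shift}
F_{P_0}(g)=\sum_{J\subset I}\frac{c_J}{(2\pi)^{|J|}}\int_{u\in\C^J,\ \re u=-a_J/2}\widehat\kappa(u)\,\cc_J(g,\widehat f(u)_J,u)\,|du|,
\end{equation}
and the integrals converge absolutely, locally uniformly in $g$. The term $J=\emptyset$ is $c_\emptyset\widehat\kappa(0)\int f\,dm$. Rescale $\kappa$ so that $c_\emptyset\widehat\kappa(0)=1$.

\medskip
\noindent\textit{Step 3: from the constant term to $F$.}
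Let $J\neq\emptyset$. Define $F_{J,T}$ as the term $J$ of (\ref{shift}), with $E_J$ in place of $\cc_J$, and with a smooth cut-off to $|\mathrm{Im}\,u|\leq2T$ which equals $1$ for $|\mathrm{Im}\,u|\leq T$. By the definition of $f_J$,
$$
\widehat f(u)_J=\int_{\R^J}f_J(\cdot,t)\,e^{\la a_J+u,t\ra}\,dt\qquad(u\in\C^J).
$$
The classical Plancherel formula therefore gives
$$
\int_{\re u=-a_J/2}\|\widehat f(u)_J\|^2_{L^2(\sigma_J)}\,|du|=(2\pi)^{|J|}\,\|f_J\|^2_{L^2(m_J)} .
$$
Since $\widehat\kappa$ is bounded on the contour, (E3) shows that $F_{J,T}$ converges in $L^2(\mu)$ as $T\to\infty$. The limit $F_J$ satisfies $\|F_J\|_{L^2(\mu)}\ll\|f_J\|_{L^2(m_J)}$.

We claim that
$$
F^\circ:=F-\int f\,dm-\sum_{J\neq\emptyset}F_J
$$
vanishes. Define $F^\circ_T$ in the same way, using the $F_{J,T}$. By (E1) it is concentrated on $P_0$. By (\ref{shift}) its constant term along $P_0$ tends to $0$ locally uniformly.

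Convolve on the right with $\varrho\in C_c^\infty(G(\R))$. This operation maps $L^2(\mu)$ continuously into the functions of a fixed moderate growth, and cusp forms decrease rapidly. So both properties pass to the limit: $F^\circ*\varrho$ is concentrated on $P_0$, and its constant term is zero. By (E4), $F^\circ*\varrho=0$. As $\varrho$ is arbitrary, $F^\circ=0$. This proves the inequality for the functions of Step 2.

\medskip
\noindent\textit{Step 4: general $f$.}
Approximate $f$ in $L^2(m)$ by functions $f^{(n)}$ as in Step 2, with supports in a fixed compact set. Then $f^{(n)}_J\to f_J$ in $L^2(m_J)$ for every $J$. By (\ref{siegel}) and the decay of $\kappa$,
$$
\|\Theta(\kappa*(f-f^{(n)}))\|_{L^1(\mu)}\ll\|f-f^{(n)}\|_{L^1(m)}\to0 .
$$
Pass to a subsequence which converges almost everywhere, and apply Fatou's lemma.
\end{proof}

\subsection{Hitting star-shaped sets}

A Borel set $S\subset Y$ is \emph{star-shaped} if $(x,t)\in S$ and $t'\leq t$ imply $(x,t')\in S$.

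\begin{theorem}\label{mink}
Let $S\subset Y$ be star-shaped. Let $f$ be a bounded Borel function with compact support, vanishing outside $S$, with $\int f\,dm>0$. Then
$$
\mu\{\Gamma g\;;\;\Lambda_g\cap S=\emptyset\}\ll\Big(\int f\,dm\Big)^{-2}\sum_{\emptyset\neq J\subset I}\|f_J\|^2_{L^2(m_J)},
$$
with a constant independent of $S$ and $f$.

If $P$ is maximal, this measure is $\ll1/m(S)$. In that case, $m(S)=\infty$ implies that $\Lambda_g$ meets $S$ for almost every $g$.
\end{theorem}

\begin{proof}
Since $\kappa$ is supported in $\{t\leq0\}$, the function $\kappa*f$ vanishes outside $S$. So $\Theta(\kappa*f)(g)=0$ whenever $\Lambda_g$ misses $S$. The first assertion follows from Proposition \ref{var} and Chebyshev's inequality. If $P$ is maximal, the only term is $J=I$. Take for $f$ the indicator function of the intersection of $S$ with a large compact set.
\end{proof}

\section{Diophantine approximation}\label{S4}

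\subsection{Test sets and Hausdorff measure}

A compact subset $\Omega$ of a manifold $Z$ is \emph{$\theta$-regular} if it carries a measure $\nu$ with $\nu(B(z,r))\asymp r^\theta$ for $z\in\Omega$ and $r\leq1$. Such sets exist for every $\theta\in[0,\dim Z]$: take a point, a cube, or the product of a cube and a self-similar Cantor set.

A \emph{piece} of $\Omega$ is a member of a fixed countable basis of non-empty relatively open subsets. If $\Omega'$ is a piece, or $\Omega$ itself, then for small $r$
\begin{equation}\label{tube}
\mathrm{vol}\,\nn_r(\Omega')\asymp r^{\dim Z-\theta},
\end{equation}
with constants depending on $\Omega'$. If $\theta>0$, then $\Omega$ has no isolated points.

\begin{lemma}\label{slice}
Let $G(\R)$ act smoothly and transitively on a compact manifold $Z$. Let $\Omega\subset Z$ be $\theta$-regular with $\theta<\dim Z$, and put $s=\dim Z-\theta$. Let $W\subset Z$ be a Borel set such that $Wg\cap\Omega$ is dense in $\Omega$ for almost every $g\in G(\R)$. Then $\hh^s(W\cap O)=\hh^s(O)$ for every open set $O\subset Z$.
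\end{lemma}

\begin{proof}
If $\theta=0$, then $\Omega$ is finite. For $z\in\Omega$ we have $zg^{-1}\in W$ for almost every $g$, so $W$ has full measure.

Let $\theta>0$, and suppose that $\hh^s(W\cap O)<\infty$ for some non-empty $O$. Choose a non-empty, relatively compact open set $G_0\subset G(\R)$ such that $Og$ meets $\Omega$ for all $g\in G_0$. For almost every $g\in G_0$ the set $(W\cap O)g\cap\Omega$ is infinite, because it is dense in $Og\cap\Omega$.

For each $n$, cover $W\cap O$ by balls $B_{n,k}$ of radii $r_{n,k}\leq1/n$, so that $\sum_kr_{n,k}^s$ is bounded in $n$. Let $N_n(g)$ be the number of $k$ such that $B_{n,k}\,g$ meets $\Omega$. For $z\in Z$ and Borel $A\subset Z$, the Haar measure of $\{g\in G_0\;;\;zg\in A\}$ is $\ll\mathrm{vol}\,A$, uniformly in $z$. So (\ref{tube}) gives
$$
\int_{G_0}N_n(g)\,dg\ll\sum_kr_{n,k}^s\ll1 .
$$
By Fatou's lemma, $\liminf_nN_n(g)$ is finite for almost every $g\in G_0$. But this lower limit is at least the cardinality of $(W\cap O)g\cap\Omega$, a contradiction.
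\end{proof}

\subsection{Proof of Theorem \ref{T1}}

\noindent\textbf{Upper estimate.}
Fix $\varepsilon>0$. As $H(v)\to\infty$, the vector $(\log H_i(v)/\log H(v))_{i\in I}$ approaches the compact set $\Sigma$. So there is a finite set $\Sigma_\varepsilon\subset\Sigma$ such that every $v$ of large height belongs to one of the sets
$$
V_h=\{v\in X(\Q)\;;\;H_i(v)\leq H(v)^{h_i+\varepsilon}\mbox{ for all }i\},\qquad h\in\Sigma_\varepsilon .
$$
Fix $h\in\Sigma_\varepsilon$ and $J\subset I$. By Lemma \ref{count}, the points of $V_h$ with $T\leq H(v)<2T$ have $\ll T^{\la a_J,h\ra+O(\varepsilon)}$ distinct images in $X_J(\Q)$. The $T^{-\tau}$-neighborhood of a fiber of $\pi_J$ is covered by $\ll T^{\tau(d-d_J)}$ balls of radius $T^{-\tau}$.

Summing over dyadic $T$, we see that the points of $W_\tau$ with infinitely many approximants in $V_h$ form a set of dimension at most
$$
d-d_J+\la a_J,h\ra/\tau+O(\varepsilon).
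$$
Choose the best $J$ for each $h$, and let $\varepsilon\to0$. This gives $\dim_HW_\tau\leq\delta(\tau)$. If $\tau>\tau_0$ then $\delta(\tau)<d$, so $W_\tau$ has measure zero.

\medskip
\noindent\textbf{Lower estimate.}
Fix $\tau'>\tau$, a point $h\in\Sigma$ with all $h_i>0$, and $\theta\in[0,d)$ such that
\begin{equation}\label{theta}
\theta>d_J-\la a_J,h\ra/\tau'\qquad\mbox{for all }J\neq\emptyset .
\end{equation}
We shall prove that
\begin{equation}\label{goal}
\hh^{d-\theta}(W_\tau\cap O)=\hh^{d-\theta}(O)\qquad\mbox{for every open }O\subset X(\R).
\end{equation}
By continuity, $\tau'$, $h$ and $\theta$ can be chosen with $d-\theta$ arbitrarily close to $\delta(\tau)$. If $\tau<\tau_0$, they can be chosen with $\theta=0$. So (\ref{goal}) completes the proof of both parts of the theorem.

\medskip
\noindent\textit{Step 1: a test set with large projections.}
We construct a $\theta$-regular set $\Omega\subset X(\R)$ whose measure $\nu$ satisfies
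\begin{equation}\label{frost}
\nu\big(\pi_J^{-1}B(x',r)\big)\ll r^{\min(\theta,d_J)}\qquad(J\subset I,\ x'\in X_J(\R),\ r\leq1).
\end{equation}
If $\theta=0$, take a point. Otherwise let $k=\lceil\theta\rceil\leq d$. Choose a smooth map $\phi$ from a neighborhood of $0\in\R^k$ to $X(\R)$, with generic differential at $0$. Then, for each $J$, the differential of $\pi_J\circ\phi$ is injective on the span of the first $\min(k,d_J)$ coordinate vectors.

For small $\epsilon$ put $\Omega=\phi([0,\epsilon]^{k-1}\times\Omega_0)$, where $\Omega_0\subset[0,\epsilon]$ is $(\theta-k+1)$-regular. Let $\nu$ be the image of the product measure. If $d_J\geq k$, then $\pi_J\circ\phi$ is bi-Lipschitz, and (\ref{frost}) holds with exponent $\theta$. If $d_J\leq k-1$, it is bi-Lipschitz in the first $d_J$ variables, uniformly in the others. Fubini's theorem then gives (\ref{frost}) with exponent $d_J$.

\medskip
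\noindent\textit{Step 2: the cusps hit a neighborhood of each piece.}
Fix a piece $\Omega'$. For $T\in\N$ put $r=e^{-\tau'T}$ and
$$
S_T=\nn_r(\Omega')\times\{t\leq Th\},\qquad\varphi(x)=r^{-d}\,\nu(\Omega'\cap B(x,r)).
$$
The set $S_T$ is star-shaped. Let $f(x,t)=\varphi(x)$ if $Th-t\in[0,1]^I$, and $f(x,t)=0$ otherwise. Then $f$ vanishes outside $S_T$. Since $\int\varphi\,d\sigma_I\asymp1$, we have $\int f\,dm\asymp e^{T\la a,h\ra}$.

A ball of radius $r$ meets a fiber of $\pi_J$ in a set of fiber measure $\ll r^{d-d_J}$. By (\ref{frost}), therefore,
$$
\varphi_J(x')\ll r^{-d_J}\,\nu\big(\pi_J^{-1}B(x',Cr)\big)\ll r^{-\max(d_J-\theta,0)} .
$$
As $\int\varphi_J\,d\sigma_J\asymp1$, the same bound holds for $\|\varphi_J\|^2_{L^2(\sigma_J)}$. On the unit cube of values of $t\in\R^J$ which supports it, $f_J$ is $\asymp e^{T\la a-a_J,h\ra}\varphi_J$. Hence
$$
\frac{\|f_J\|^2_{L^2(m_J)}}{(\int f\,dm)^2}\ll\exp\Big(T\big(\tau'\max(d_J-\theta,0)-\la a_J,h\ra\big)\Big).
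$$
For $J\neq\emptyset$ the coefficient of $T$ is negative, by (\ref{theta}) and because $\la a_J,h\ra>0$. By Theorem \ref{mink} and the Borel--Cantelli lemma, for almost every $g$ the set $\Lambda_g$ meets $S_T$ for all large $T$.

\medskip
\noindent\textit{Step 3: conclusion.}
Fix $g\in G(\R)$ for which this holds for every piece. If $\theta=0$, assume also that $\Omega$ is disjoint from $X(\Q)g$, which is true for almost every $g$. By (\ref{cocycle}), there is $C_g$ such that $t(\gamma g)\leq Th$ implies $H(P\gamma)\leq C_ge^T$. So for every $T_0$ the relatively open set
$$
\bigcup_{T\geq T_0}\ \bigcup_{H(v)\leq C_ge^T}\{x\in\Omega\;;\;\dist(x,vg)<e^{-\tau'T}\}
$$
meets every piece, and is thus dense in $\Omega$.

By Baire's theorem, the points which belong to all these sets, and not to the countable set $X(\Q)g$, are dense in $\Omega$. For such a point $x$ there are infinitely many $v$ with $\dist(xg^{-1},v)\ll_gH(v)^{-\tau'}$. Their heights tend to infinity and $\tau'>\tau$, so $xg^{-1}\in W_\tau$. Thus $W_\tau g\cap\Omega$ is dense in $\Omega$ for almost every $g$, and Lemma \ref{slice} gives (\ref{goal}). \qed

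\subsection{Resonant sets and proofs of Theorems \ref{T2} and \ref{T4}}

In this subsection $P$ is maximal. So $a$ and $\chi$ are numbers, and $b=a/\chi$.

Let $G(\R)$ act smoothly and transitively on a compact manifold $Z$ of dimension $d_Z$. Let $\rr\subset Z\times X(\R)$ be invariant under the diagonal action. For $x\in X(\R)$ define the \emph{resonant set} $\rr_x=\{z\;;\;(z,x)\in\rr\}$. We assume that, for some integer $c\in[1,d_Z]$:
\begin{itemize}
\item[(R1)] $\rr$ contains a non-empty invariant submanifold $\rr^0$ of codimension $c$ in $Z\times X(\R)$;
\item[(R2)] for $r\leq1$, each $\rr_x$ is covered by $\ll r^{c-d_Z}$ balls of radius $r$, uniformly in $x$.
\end{itemize}

\begin{theorem}\label{res}
Let $\psi$ be an approximating function, and let
$$
W=\{z\in Z\;;\;\dist(z,\rr_v)<\psi(H(v))\mbox{ for infinitely many }v\in X(\Q)\}.
$$
Let $s=d_Z-c+\sigma$ with $0<\sigma\leq c$. Then $\hh^s(W)=0$ if $\sum_qq^{b-1}\psi(q)^\sigma$ converges, and $\hh^s(W)=\hh^s(Z)$ if it diverges.
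\end{theorem}

\begin{proof}
\textit{Convergence.}
By Lemma \ref{count} there are $\ll T^b$ points $v$ with $T\leq H(v)<2T$. By (R2), the $\psi(T)$-neighborhoods of their resonant sets are covered by $\ll T^b\psi(T)^{c-d_Z}$ balls of radius $\psi(T)$. The sum of the $s$-th powers of the radii is $\ll T^b\psi(T)^\sigma$. Since $\psi$ is monotonic, this is summable over dyadic $T$. Hence $\hh^s(W)=0$.

\medskip
\noindent\textit{Divergence.}
Put $\theta=c-\sigma=d_Z-s$, so that $0\leq\theta<c$. Both projections of $\rr^0$ are submersions, being equivariant maps onto homogeneous spaces. Fix $(z_0,x_0)\in\rr^0$. Let $Z_0\subset Z$ be a small $c$-dimensional disc through $z_0$, transversal to the fiber of $\rr^0$ over $x_0$.

By the implicit function theorem there are a neighborhood $V$ of $x_0$ and a smooth map $\xi:V\to Z_0$ whose graph is $\rr^0\cap(Z_0\times X(\R))$ near $(z_0,x_0)$. In particular $\xi(x)\in\rr_x$. The map $\xi$ is a submersion, because $\rr^0\to Z$ is one.

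Choose a $\theta$-regular set $\Omega\subset\xi(V)$. Apply (\ref{tube}) in $Z_0$. For every piece $\Omega'$ and small $r$ we get
\begin{equation}\label{xi}
\sigma_I\{x\in V\;;\;\dist(\xi(x),\Omega')<r\}\gg r^{c-\theta}=r^\sigma .
\end{equation}
Also $\xi^{-1}(\Omega)$ has measure zero, since $\theta<c$.

For $n_1,n_2\in\N$ and a piece $\Omega'$ let
$$
S(n_1,n_2,\Omega')=\left\{(x,t)\in V\times\R\;;\;\dist(\xi(x),\Omega')<\min\Big(\frac{\psi(n_1e^{\chi t})}{n_1},\ \frac1{n_2}\Big)\right\}.
$$
This set is star-shaped, because $\psi$ is non-increasing. By (\ref{xi}) and the substitution $T=e^{\chi t}$, for $T_0$ large enough its measure is
$$
\gg\int_{T_0}^\infty T^{b-1}\psi(n_1T)^\sigma\,dT=\infty .
$$
By Theorem \ref{mink}, for almost every $g$ the set $\Lambda_g$ meets all the sets $S(n_1,n_2,\Omega')$. For almost every $g$, moreover, no point $vg$ with $v\in X(\Q)$ belongs to $\xi^{-1}(\Omega)$.

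Fix $g$ with both properties. Choose $n_1$ so large that $g^{-1}$ is $n_1$-Lipschitz on $Z$, and that $H(v)\leq n_1e^{\chi t(\gamma g)}$ for all $v=P\gamma$. The latter is possible by (\ref{cocycle}). If $y(\gamma g)\in S(n_1,n_2,\Omega')$, then some $z\in\Omega'$ satisfies $\dist(z,\xi(vg))<\psi(H(v))/n_1$. Since $\xi(vg)\in\rr_{vg}=\rr_vg$, it follows that
\begin{equation}\label{hit}
\dist(zg^{-1},\rr_v)<\psi(H(v)).
\end{equation}
As $n_2\to\infty$, infinitely many different $v$ occur, because each $\xi(vg)$ is at a positive distance from $\Omega$.

So for every $T$, the relatively open set of points $z\in\Omega$ which satisfy (\ref{hit}) for some $v$ with $H(v)>T$ meets every piece. By Baire's theorem $Wg\cap\Omega$ is dense in $\Omega$. Lemma \ref{slice} gives $\hh^s(W)=\hh^s(Z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Apply Theorem \ref{res} with $Z=X(\R)$, with $\rr$ the diagonal, and with $c=d$.
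\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Let $G=SL_n$, and let $X$ be the Grassmannian of $l$-dimensional subspaces with its Pl\"ucker height. Then $b=n$. Take $Z=\mathrm{Gr}(k,n)$ and
$$
\rr=\{(A,B)\;;\;\dim(A\cap B)\geq j\}.
$$
The pairs with $\dim(A\cap B)=j$ form a non-empty invariant submanifold. Its codimension is that of the locus where the map $A\to\R^n/B$ has a kernel of dimension $j$, namely $j(n-l-k+j)=c$. This gives (R1).

The sets $\rr_B$ are isometric to one another under $SO(n)$. Each is a smooth image of the compact manifold of pairs $(A',A)$ with $A'\subset A\cap B$ and $\dim A'=j$. This manifold has dimension
$$
j(l-j)+(k-j)(n-k)=k(n-k)-c,
$$
which gives (R2).

Finally, $\dist(A,\rr_B)\asymp\angle_j(A,B)$. For one inequality, rotate the first $j$ principal vectors of $A$ onto those of $B$. For the other, note that $\angle_j(\cdot,B)$ is Lipschitz and vanishes on $\rr_B$. Multiplying $\psi$ by a constant does not affect the convergence of the series, so Theorem \ref{res} gives the result.
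\end{proof}

\subsection{Proof of Corollary \ref{C3}}

We use the observation of \cite[Lemma 4.1.1]{Dr} that very good approximants to a point of a rational quadric lie on that quadric.

In the given embedding, the ideal of $X$ is generated by quadrics \cite{Ra}. Since $X$ is defined over $\Q$, it is generated by finitely many quadratic forms $Q$ with integer coefficients. Let $x\in M$ and $\|qx-p\|\leq q^{-\alpha}$. The vector $(p,q)$ differs from $q(x,1)$ by $O(q^{-\alpha})$, and $Q(x,1)=0$. Hence $Q(p,q)=O_x(q^{1-\alpha})$. This number is an integer and $\alpha>1$, so it vanishes for large $q$. Therefore $p/q\in X(\Q)$.

Reducing $p/q$ to lowest terms preserves the inequality. For $x\notin\Q^n$, infinitely many distinct reduced fractions occur. On compact subsets of $M$, the height of a reduced fraction is comparable to $q$, and the Riemannian distance is comparable to the norm distance. So for every $\varepsilon>0$,
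$$
W_{1+\alpha+\varepsilon}\cap M\ \subset\ \mathcal{S}_\alpha(M)\ \subset\ W_{1+\alpha-\varepsilon}\cup\Q^n .
$$
The set $M$ is open and non-empty in $X(\R)$, and $\delta$ is continuous. The corollary now follows from Theorem \ref{T1}(1). \qed

\end{document}
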